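\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Span}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Om}{\Omega}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
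\newcommand{\e}{\varepsilon}
\newcommand{\bdry}{\partial\Omega}
\newcommand{\hil}{\mathrm{d}_{\Omega}}
\newcommand{\spl}{\mathrm{d}_{\mathrm{spl}}}
\newcommand{\wh}{\widehat}

\begin{document}

\title{A Rank One Hilbert Geometry without Relative Hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed convex real projective $4$-manifold whose fundamental group contains a rank one isometry but is not relatively hyperbolic. Thus the relative hyperbolicity that Benoist's decomposition provides in dimension three does not persist in general. The half triangles of our domain link up into a connected invariant network, while an explicit axis avoids all of them. As applications, we show that the group has quadratic divergence and that the simplicial distance on the boundary takes every finite value.
\end{abstract}

\maketitle
\tableofcontents

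\section{Introduction}

An open set $\Om\subset\Pb(\Rb^{d+1})$ is a \emph{properly convex domain} if it is bounded and convex in some affine chart. Cross-ratios endow $\Om$ with its \emph{Hilbert metric} $\hil$, and the group $\Aut(\Om)$ of projective maps preserving $\Om$ acts properly by isometries. If a discrete subgroup $\G\le\Aut(\Om)$ acts co-compactly, then $(\Om,\G)$ is a \emph{divisible Hilbert geometry}. For torsion-free $\G$, the quotient $\Om/\G$ is a \emph{closed convex projective manifold}. The round ball and the simplex are the basic examples; they model negative and zero curvature respectively.

How hyperbolic $\G$ is depends on the line segments in $\bdry$. Benoist proved that $\G$ is Gromov hyperbolic exactly when there are none \cite{Ben04}. Islam \cite{Isl} found a version of this principle for a single element. A projective geodesic $(x,y)\subset\Om$ with $x,y\in\bdry$ is \emph{contained in a half triangle} if $[x,z]\cup[z,y]\subset\bdry$ for some $z\in\bdry$. An automorphism is a \emph{rank one isometry} if it translates along an axis and none of its axes is contained in a half triangle. The pair $(\Om,\G)$ has \emph{rank one} if $\G$ contains such an element. Islam showed that rank one isometries are contracting, so that $\G$ is then acylindrically hyperbolic or virtually cyclic. By Zimmer's rank rigidity theorem \cite{Zim}, every divisible Hilbert geometry that is irreducible and not symmetric has rank one.

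In all the examples that we know from the literature, the group has a much stronger property: it is hyperbolic relative to a finite, possibly empty, collection of proper subgroups. We abbreviate this to \emph{relatively hyperbolic}.

\begin{question}\label{ques:main}
If $(\Om,\G)$ is a divisible rank one Hilbert geometry, must $\G$ be relatively hyperbolic?
\end{question}

The answer is yes for $d\le 3$. In dimension three this comes from Benoist's decomposition of the quotient into hyperbolic pieces \cite{Ben06}; see also \cite{IZ23}. In higher dimensions, the strictly convex examples have hyperbolic groups. The examples built from Coxeter groups in \cite{Ben06,CLM,LMR} are hyperbolic relative to virtually abelian subgroups. The examples of Blayac--Viaggi \cite{BV}, which exist for every $d\ge3$, are hyperbolic relative to subgroups of the form $\Zb\times H$. There is also a detailed structure theory that takes relative hyperbolicity as its hypothesis \cite{IZ23,IZ22,Wei}. A positive answer would bring every irreducible non-symmetric divisible domain within that theory. To our knowledge, Question \ref{ques:main} has been open in every dimension $d\ge4$.

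Our main result is that the answer is no, in the lowest possible dimension.

\begin{theorem}[see Parts \ref{part:construction} and \ref{part:hyperbolicity}]\label{thm:main}
There is a divisible Hilbert geometry $(\Om,\G)$, with $\Om\subset\Pb(\Rb^5)$ and $\G$ strongly irreducible, such that:
\begin{enumerate}
\item $\G$ contains a rank one isometry and is acylindrically hyperbolic,
\item no finite index subgroup of $\G$ is relatively hyperbolic.
\end{enumerate}
In particular, there is a closed convex projective $4$-manifold of rank one whose fundamental group is not relatively hyperbolic.
\end{theorem}

\subsection*{Half triangles versus relative hyperbolicity}
The idea that we take from \cite{Isl} is that flatness can be read from half triangles, one axis at a time. This test requires no coarse model of the group. So we are free to arrange so many triangles that they link up into a connected $\G$-invariant network, provided one axis stays clear of them. The network rules out relative hyperbolicity, and the axis still gives acylindrical hyperbolicity.

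To build the network, we glue copies of one compact hyperbolic polytope by pseudo-reflections. This is a form of bulging \cite{JM,Gol}. Around each acute ridge the holonomy has eigenvalues $\lambda>\mu>1=1=1$, and the tiles accumulate on a supporting hyperplane. We obtain $\G$ by adjoining reflections in all these hyperplanes.

The closest earlier work is \cite{BV}. Opening an acute ridge by bulging, and doubling along the resulting boundary, are ideas from that paper. There the opened ridges are pairwise disjoint, and they give the peripheral subgroups. Here they cross one another, and each crossing produces a triangle. Lemma \ref{lem:mirrors} shows that convexity survives the crossings. Abresch--Schroeder \cite{AS} studied a related Riemannian configuration, formed by orthogonal surfaces in a hyperbolic $4$-manifold.

\subsection*{Applications}
The example differs from the relatively hyperbolic and the higher rank ones both at infinity and in its coarse geometry.

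\subsection{Polygonal paths in the boundary}
The \emph{simplicial distance} $\spl(x,y)$ between $x,y\in\bdry$ is the least number of segments in a polygonal path in $\bdry$ from $x$ to $y$. It is $\infty$ if there is no such path. For an irreducible divisible domain, Zimmer proved that $\spl$ is at most $2$ if it is everywhere finite \cite[Theorem 1.4]{Zim}. No such bound holds for individual pairs of points.

\begin{proposition}[see Section \ref{sec:applications}]\label{prop:simplicial}
For the domain of Theorem \ref{thm:main}, $\spl$ takes every value in $\{0,1,2,\dots\}\cup\{\infty\}$.
\end{proposition}

This resembles the Tits boundary of the CAT(0) spaces of Croke--Kleiner \cite{CK}.

\subsection{Divergence}
Uniform lattices of higher rank have linear divergence, while one-ended relatively hyperbolic groups have at least exponential divergence \cite{DMS,Sis}. A third type occurs among divisible Hilbert geometries.

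\begin{proposition}[see Section \ref{sec:applications}]\label{prop:divergence}
The group of Theorem \ref{thm:main} has quadratic divergence.
\end{proposition}

Our polytope is specific to dimension four, and we leave the following open.

\begin{question}
Does the analogue of Theorem \ref{thm:main} hold in every dimension $d\ge5$?
\end{question}

\subsection*{Outline of the paper}
Part \ref{part:prelim} collects the results that we quote and proves a tiling theorem for pseudo-reflections. In Part \ref{part:construction} we construct $(\Om,\G)$ and show that it is divisible. Part \ref{part:hyperbolicity} completes the proof of Theorem \ref{thm:main}, and Part \ref{part:applications} contains the applications.

\part{Preliminaries}\label{part:prelim}

\section{Notation}

\begin{enumerate}
\item $V$ is a finite dimensional real vector space. We write $[x]\in\Pb(V)$ for the class of a non-zero vector, and $\Pb(X)$ for the image of $X\setminus\{0\}$.
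\item For $\alpha\in V^*$ and $b\in V$, the map $\alpha\otimes b$ is $x\mapsto\alpha(x)b$.
\item A closed convex cone $K\subset V$ is \emph{proper} if it has non-empty interior and contains no line. In that case $\Pb(\inte K)$ is a properly convex domain.
\item A linear group is \emph{strongly irreducible} if all its finite index subgroups are irreducible.
\item The word metric on a Coxeter group $W$ is denoted by $d_W$.
\end{enumerate}

\section{Hilbert Geometries and Relatively Hyperbolic Groups}

\subsection{Invariant cones}

\begin{observation}\label{obs:proper}
Suppose $T\subsetneq V$ is a convex cone with non-empty interior that is invariant under an irreducible group. Then $\overline T$ is proper.
\end{observation}
\begin{proof}
A dense convex subset of $V$ is all of $V$, so $\overline T\neq V$. The largest linear subspace in $\overline T$ is invariant, hence zero.
\end{proof}

\subsection{Rank one isometries}
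An \emph{axis} of $\g\in\Aut(\Om)$ is a non-empty intersection of $\Om$ with a $\g$-invariant projective line. We call $\g$ a \emph{rank one isometry} if it has positive translation length, it has an axis, and none of its axes is contained in a half triangle \cite[Definition 6.3]{Isl}.

An element is \emph{biproximal} if it has exactly one eigenvalue of largest modulus and one of smallest modulus, counted with multiplicity. Such a $\g$ has positive translation length. If it has an axis, then this axis is unique and joins the two corresponding eigenlines $\g^+$ and $\g^-$ \cite[Corollary 5.4]{Isl}.

\begin{theorem}[{\cite[Proposition 6.5, Corollary 6.7, Lemma 10.3, Theorem 1.4]{Isl}}]\label{thm:islam}
Suppose $\g\in\Aut(\Om)$ is a rank one isometry with axis $\ell=(\g^-,\g^+)$.
\begin{enumerate}
\item No non-trivial segment in $\bdry$ contains $\g^+$ or $\g^-$. Moreover $\g^{\pm n}x\to\g^{\pm}$ for every $x\in\overline\Om\setminus\{\g^{\mp}\}$.
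\item There are a closest-point projection $\pi_\ell:\Om\to\ell$ and a constant $c_\ell>0$ with the following property. If $\hil(\pi_\ell x,\pi_\ell y)\ge c_\ell$, then $[x,y]$ passes within $c_\ell$ of both $\pi_\ell x$ and $\pi_\ell y$.
\item A discrete subgroup of $\Aut(\Om)$ that contains $\g$ is virtually cyclic or acylindrically hyperbolic.
\end{enumerate}
\end{theorem}

\subsection{Parabolic subgroups}
In a relatively hyperbolic group, the conjugates of the peripheral subgroups are called \emph{maximal parabolic}. We need only the following properties.

\begin{fact}[{\cite[Proposition 2.36]{Osi06a}, \cite[Theorem 4.3]{Osi06b}}]\label{fact:parabolic}\
\begin{enumerate}
\item Distinct maximal parabolic subgroups have finite intersection, and an infinite maximal parabolic subgroup is its own normalizer.
\item An element of infinite order whose centralizer is not virtually cyclic lies in a maximal parabolic subgroup.
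\end{enumerate}
\end{fact}

By (1), the subgroup in (2) is unique and contains the whole centralizer.

\section{Tilings by Pseudo-reflections}\label{sec:tiling}

In this section we adapt the theorem of Tits and Vinberg on reflection groups \cite{Vin}. The induction is the classical one. The difference is that a ridge of positive angle may be surrounded by infinitely many tiles, provided successive tiles shrink fast enough.

Let $S$ be a set, possibly infinite. For each $s\in S$, let $\alpha_s\in V^*$ and $b_s\in V$ satisfy $\alpha_s(b_s)=1$. Set
\[
C:=\{x\in V:\alpha_s(x)\ge0\text{ for all }s\in S\},\qquad c_{ss'}:=-\alpha_s(b_{s'}).
\]
For $t>0$, the \emph{pseudo-reflection}
\[
\sigma_s(t):=\Id-(1+t)\,\alpha_s\otimes b_s
\]
fixes $\ker\alpha_s$ pointwise and sends $b_s$ to $-tb_s$. Its inverse is $\sigma_s(1/t)$. Let $W$ be the right-angled Coxeter group generated by $S$ in which $s\ne s'$ commute exactly when $c_{ss'}=c_{s's}=0$.

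\begin{definition}\label{defn:system}
These data, together with a function $t:W\times S\to(0,\infty)$, form a \emph{tiling system} if the following hold for all $w\in W$ and all distinct $s,s'\in S$.
\begin{enumerate}[(A)]
\item $C$ has non-empty interior, and $c_{ss'},c_{s's}$ are both zero or both positive.
\item $t(ws,s)=1/t(w,s)$. If $s$ and $s'$ commute, then $t(ws',s)=t(w,s)$.
\item If $0<c_{ss'}c_{s's}<1$, then $t(wss',s)=t(w,s)$, and the numbers $t=t(w,s)$ and $t'=t(ws,s')$ satisfy
\begin{equation}\label{eqn:bulge}
c_{ss'}c_{s's}(1+t)(1+t')>\big(\sqrt t+\sqrt{t'}\big)^2.
\end{equation}
\end{enumerate}
\end{definition}

Note that \eqref{eqn:bulge} is unchanged when $(t,t')$ is replaced by $(1/t,1/t')$. Define $g_w\in\GL(V)$ by
\[
g_1=\Id,\qquad g_{ws}=g_w\,\sigma_s(t(w,s)).
\]
By (B), this rule is consistent along every defining relation of $W$, so $g_w$ is well defined. The \emph{tile} $C_w:=g_wC$ is cut out by the functionals $\alpha_{w,s}:=\alpha_s\circ g_w^{-1}$. With $\tau=1/t(w,s)$ and $s'\ne s$, we have
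\begin{equation}\label{eqn:roots}
\alpha_{ws,s}=-\tau\,\alpha_{w,s},\qquad
\alpha_{ws,s'}=\alpha_{w,s'}+(1+\tau)\,c_{s's}\,\alpha_{w,s}.
\end{equation}

\begin{proposition}\label{prop:tiling}
For any tiling system:
\begin{enumerate}
\item if $d_W(w,w's)>d_W(w,w')$, then $\alpha_{w',s}\ge0$ on $C_w$,
\item if $w\ne w'$, then $\inte C_w$ is disjoint from $C_{w'}$,
\item the cone $T:=\bigcup_{w\in W}C_w$ is convex,
\item if $W$ is infinite, then $T\ne V$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We induct on $d_W(w,w')$, the case $w=w'$ being clear. Fix $x\in C_w$. Choose $s'$ with $d_W(w,w's')<d_W(w,w')$, and let $w_0$ be the element of the coset $w'\langle s,s'\rangle$ closest to $w$. By induction, $\alpha_{w_0,s}(x)\ge0$ and $\alpha_{w_0,s'}(x)\ge0$. If $s$ and $s'$ commute, then $w'=w_0s'$ and $\alpha_{w',s}=\alpha_{w_0,s}$, so we are done.

Otherwise there is an alternating sequence $s_1,s_2,\dots$ in $\{s,s'\}$ and an $n$ such that $w'=w_0s_1\cdots s_n$ and $s_{n+1}=s$. Multiplying $\alpha_s$ and dividing $b_s$ by a positive number, we may assume $c_{ss'}=c_{s's}=:c$. Put
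\[
w_k:=w_0s_1\cdots s_k,\qquad \tau_k:=1/t(w_{k-1},s_k),\qquad z_k:=\alpha_{w_{k-1},s_k}(x).
\]
We must show that $z_{n+1}\ge0$. By \eqref{eqn:roots},
\[
z_1\ge0,\qquad z_2\ge c(1+\tau_1)z_1,\qquad
z_{k+1}=c(1+\tau_k)z_k-\tau_{k-1}z_{k-1}\quad(k\ge2).
\]
It suffices to find numbers $y_k>0$ with
\begin{equation}\label{eqn:y}
y_1\le c(1+\tau_1),\qquad y_k+\frac{\tau_{k-1}}{y_{k-1}}\le c(1+\tau_k)\quad(k\ge2).
\end{equation}
Indeed, induction on $k$ then gives $z_{k+1}\ge y_kz_k\ge0$.

If $c\ge1$, take $y_k=\tau_k$. If $c<1$, then $\tau_{k+2}=\tau_k$ by (C), and we take
\[
y_k=\frac{c(1+\tau_k)\sqrt{\tau_k}}{\sqrt{\tau_1}+\sqrt{\tau_2}}.
\]
By \eqref{eqn:bulge}, $y_ky_{k-1}\ge\sqrt{\tau_k\tau_{k-1}}$. Hence $\tau_{k-1}/y_{k-1}\le y_k\sqrt{\tau_{k-1}/\tau_k}$, which gives \eqref{eqn:y}.

(2) Choose $s$ with $d_W(w,w's)<d_W(w,w')$. By (1), the non-zero functional $\alpha_{w's,s}$ is non-negative on $C_w$, hence positive on $\inte C_w$. By \eqref{eqn:roots}, it is non-positive on $C_{w'}$.

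(3) Let $x\in C_w$ and $y\in C_{w'}$. We show that the segment from $x$ to $y$ lies in $T$, by induction on $d_W(w,w')$. We may assume $y\notin C_w$. By (1), $\alpha_{w,s}(y)<0$ is possible only for the finitely many $s$ with $d_W(ws,w')<d_W(w,w')$. So the last point $z$ of the segment that lies in $C_w$ satisfies $\alpha_{w,s}(z)=0$ for one such $s$. Then $z\in C_{ws}$ by \eqref{eqn:roots}, and the induction hypothesis applies to $z$ and $y$.

(4) Let $x\in\inte C$ and suppose $-x\in C_w$. By (1), $d_W(w,s)<d_W(w,1)$ for every $s\in S$. Only a finite Coxeter group has such an element $w$.
\end{proof}

\part{Construction of a divisible Hilbert geometry}\label{part:construction}

From now on $V=\Rb^5$, with basis $e_0,\dots,e_4$ and coordinates $x_0,\dots,x_4$.

\section{A Polytope and its Tiling}\label{sec:polytope}

\subsection{The polytope}
Let $\rho:=41/20$ and $S:=S_1\sqcup S_2$, where
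\[
S_1:=\{1,2,3,4\}\times\{\pm1\},\qquad S_2:=\{\pm1\}^4.
\]
We think of $(i,\eta)\in S_1$ as the facet $x_i=\eta$ of the cube $[-1,1]^4$, and of $\e\in S_2$ as a vertex of this cube. Elements of $S_k$ have \emph{type} $k$. Define
\begin{align*}
\alpha_{(i,\eta)}(x)&:=x_0-\eta x_i, &
b_{(i,\eta)}&:=-\frac{e_0+\rho\eta e_i}{\rho-1},\\
\alpha_\e(x)&:=\rho x_0-\sum_{i=1}^4\e_ix_i, &
b_\e&:=-\frac{e_0+\sum_{i=1}^4\e_ie_i}{4-\rho}.
\end{align*}
Then $\alpha_s(b_s)=1$ for all $s$. The cone $C$ is the cone over the compact polytope
\[
P:=\Big\{x: x_0=1,\ \ |x_i|\le1\text{ for }1\le i\le4,\ \ \sum_{i=1}^4|x_i|\le\rho\Big\},
\]
and $e_0\in\inte C$. Direct substitution gives the numbers $c_{ss'}$.
\begin{itemize}
\item For non-opposite facets, $c_{ss'}=1/(\rho-1)=20/21$.
\item For opposite facets, $c_{ss'}=(\rho+1)/(\rho-1)>1$.
\item For vertices that differ in $k$ coordinates, $c_{ss'}=(\rho-4+2k)/(4-\rho)$. This equals $1/39$ if $k=1$ and exceeds $1$ if $k\ge2$.
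\item For a facet and a vertex,
\[
c_{(i,\eta),\e}=\frac{1-\eta\e_i}{4-\rho},\qquad
c_{\e,(i,\eta)}=\frac{\rho(1-\eta\e_i)}{\rho-1}.
\]
Both vanish if the vertex lies in the facet, and both exceed $1$ otherwise.
\end{itemize}
Thus (A) holds, and two distinct generators commute exactly when they are a facet and one of its vertices.

Call $\{s,s'\}$ an \emph{acute pair} if $0<c_{ss'}c_{s's}<1$. The acute pairs in $S_1$ correspond to the square faces of the cube, and those in $S_2$ to its edges. There are no others. Call $J\subset S$ \emph{admissible} if each $J_k:=J\cap S_k$ is empty, a singleton or an acute pair, and every element of $J_1$ commutes with every element of $J_2$.

\begin{lemma}\label{lem:faces}
For every $x\in P$, the set $J=\{s\in S:\alpha_s(x)=0\}$ is admissible.
\end{lemma}
\begin{proof}
Since $\rho<3$, at most two of $x_1,\dots,x_4$ equal $\pm1$. So $J_1$ has at most two elements, and they are not opposite.

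If $\e\in J_2$, then $\sum_{i=1}^4|x_i|=\rho$ and $\e_ix_i=|x_i|$ for $1\le i\le4$. Since $\rho>2$, at most one $x_i$ vanishes. So $J_2$ is a single vertex or a pair of adjacent vertices. If also $(i,\eta)\in J_1$, then $x_i=\eta$ and hence $\e_i=\eta$.
\end{proof}

\subsection{The bulging parameters}
Define angles $\psi_s\in(0,\pi/2)$ by
\[
\psi_{(i,\eta)}:=\frac{(2i-1)\pi}{16},\qquad
\psi_\e:=\begin{cases}
1/100 & \text{if }\e_1\e_2\e_3\e_4=1,\\
\pi/2-1/100 & \text{if }\e_1\e_2\e_3\e_4=-1.
\end{cases}
\]
As $\cos(\pi/8)<20/21$ and $\sin(1/50)<1/39$, every acute pair satisfies
\begin{equation}\label{eqn:angles}
c_{ss'}=c_{s's}>\cos(\psi_s-\psi_{s'})>0.
\end{equation}
Let $\sgn_k:W\to\{\pm1\}$ be the homomorphism that equals $-1$ on $S_k$ and $1$ on the other generators. Set
\[
t_s:=\tan^2\psi_s,\qquad t(w,s):=t_s^{\,\sgn_k(w)}\quad\text{for }s\in S_k.
\]

\begin{lemma}\label{lem:system}
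These data form a tiling system.
\end{lemma}
\begin{proof}
Condition (B) holds because commuting generators have different types. The members of an acute pair have the same type, so $t(wss',s)=t(w,s)$, and $(t,t')$ is $(t_s,1/t_{s'})$ or $(1/t_s,t_{s'})$. It suffices to check \eqref{eqn:bulge} in the first case. After multiplication by $\cos^2\psi_s\sin^2\psi_{s'}$, it reads $c_{ss'}^2>\cos^2(\psi_s-\psi_{s'})$. This follows from \eqref{eqn:angles}.
\end{proof}

\begin{remark}
The following picture is not needed in the proofs. In the Klein ball $\sum_{i=1}^4x_i^2<\rho x_0^2$, the polytope $P$ is a compact bitruncated $4$-cube, and $[b_s]$ is the pole of its facet $s$. Inequality \eqref{eqn:angles} says that $|\psi_s-\psi_{s'}|$ exceeds the dihedral angle at each acute ridge. For $\rho=2$ one obtains the ideal right-angled $24$-cell; see \cite{KS} for other deformations related to that polytope.
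\end{remark}

\subsection{The holonomy group}
Let $W^+:=\ker\sgn_1\cap\ker\sgn_2$, a normal subgroup of index four. For $v\in W^+$ we have $t(vw,s)=t(w,s)$, and therefore
\begin{equation}\label{eqn:hom}
g_{vw}=g_vg_w\qquad(v\in W^+,\ w\in W).
\end{equation}
So $\G_0:=\{g_v:v\in W^+\}$ is a subgroup of $\GL(V)$. By Proposition \ref{prop:tiling}(2), it permutes the tiles freely, with four orbits.

Suppose $s\ne s'$ have the same type, and write $c=c_{ss'}=c_{s's}$. Since $c\ne1$,
\[
V=\Sp\{b_s,b_{s'}\}\oplus(\ker\alpha_s\cap\ker\alpha_{s'}).
\]
The product $\sigma_s(t)\sigma_{s'}(t')$ is the identity on the second summand. On the first, its matrix is
\[
\begin{pmatrix}-t&(1+t)c\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\(1+t')c&-t'\end{pmatrix}.
\]
The characteristic polynomial $\chi$ of this matrix satisfies
\begin{equation}\label{eqn:charpoly}
\begin{aligned}
\chi(X)&=X^2-\big(c^2(1+t)(1+t')-t-t'\big)X+tt',\\
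\chi(1)&=(1+t)(1+t')(1-c^2).
\end{aligned}
\end{equation}

For $1\le i\le4$, let $\g_i:=g_{ss'}\in\G_0$, where $s=(i,1)$ and $s'=(i,-1)$.

\begin{lemma}\label{lem:irreducible}
The element $\g_i$ fixes $e_j$ for $j\ne0,i$. There are $\kappa_i\ne0$ and $\nu_i>1$ such that $v_i^\pm:=e_0\pm\kappa_ie_i$ is an eigenvector of $\g_i$ with eigenvalue $\nu_i^{\pm1}$. The group $\G_0$ is strongly irreducible.
\end{lemma}
\begin{proof}
Here $\g_i=\sigma_s(t_s)\sigma_{s'}(1/t_s)$, $\Sp\{b_s,b_{s'}\}=\Sp\{e_0,e_i\}$ and $c>1$. By \eqref{eqn:charpoly}, $\chi(0)=1$ and $\chi(1)<0$. So the eigenvalues on this plane are $\nu_i^{\pm1}$ with $\nu_i>1$. The sign change $x_i\mapsto-x_i$ exchanges $(\alpha_s,b_s)$ and $(\alpha_{s'},b_{s'})$, so it conjugates $\g_i$ to $\g_i^{-1}$. Hence it exchanges the two eigenlines, and they have the stated form.

Let $E\ne0$ be a subspace invariant under a finite index subgroup. Then $E$ is invariant under a positive power of each $\g_i$, and thus under the eigenprojections of $\g_i$. A non-zero vector of $E$ has $(x_0,x_i)\ne(0,0)$ for some $i$, so $E$ contains $v_i^+$ or $v_i^-$. For $j\ne0,i$, the component of this vector in $\Sp\{e_0,e_j\}$ is $e_0=(v_j^++v_j^-)/2$. Hence $E$ contains both $v_j^+$ and $v_j^-$. Together these vectors span $V$.
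\end{proof}

By Proposition \ref{prop:tiling} and Observation \ref{obs:proper},
\[
K:=\overline{\textstyle\bigcup_{w\in W}C_w}
\]
is a $\G_0$-invariant proper cone.

\section{Meridians}\label{sec:meridians}

\subsection{Local product structure}\label{subsec:product}
Fix $w\in W$ and an admissible set $J$. Define
\[
A_0:=\bigcap_{s\in J}\ker\alpha_{w,s},\qquad
A_k:=\Sp\{g_wb_s:s\in J_k\}\quad(k=1,2).
\]
The matrix $(\alpha_s(b_{s'}))_{s,s'\in J}$ is block diagonal with invertible blocks. Hence
\begin{equation}\label{eqn:splitting}
V=A_0\oplus A_1\oplus A_2,
\end{equation}
and for $s\in J_k$ the functional $\alpha_{w,s}$ vanishes on the two summands other than $A_k$. Put
\[
\Sigma_k:=\{x\in A_k:\alpha_{w,s}(x)\ge0\text{ for all }s\in J_k\},\qquad
h_v:=g_{wv}g_w^{-1}.
\]
Then $h_vC_w=C_{wv}$. For $v\in\langle J_k\rangle$, the map $h_v$ preserves $A_k$ and is the identity on the other two summands. Moreover,
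\begin{equation}\label{eqn:product}
h_{v_1v_2}=h_{v_1}h_{v_2}\qquad(v_1\in\langle J_1\rangle,\ v_2\in\langle J_2\rangle),
\end{equation}
because $\sgn_2(v_1)=1$.

\subsection{Holonomy around an acute ridge}
Now let $J=\{s,s'\}\subset S_k$ be an acute pair, and write $A=A_k$, $F=A_0$ and $\Sigma=\Sigma_k$. By \eqref{eqn:hom}, $h_{ss'}=g_{wss'w^{-1}}$ lies in $\G_0$. By \eqref{eqn:bulge} and \eqref{eqn:charpoly}, it has two distinct positive eigenvalues on $A$. They lie on the same side of $1$, since $\chi(1)>0$.

\begin{definition}
The \emph{meridian} $m(w,J)$ is the one of $h_{ss'}^{\pm1}$ whose eigenvalues on $A$ are $\lambda>\mu>1$. Its \emph{apex} is the $\lambda$-eigenline, regarded as a point of $\Pb(V)$.
\end{definition}

The set of meridians is invariant under conjugation by $\G_0$. Also $m(ws,J)=m(w,J)$ for $s\in J$, since conjugation by $s$ inverts $ss'$.

\begin{lemma}\label{lem:quadrant}
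The meridian $m=m(w,J)$ has eigenvectors $a$ and $u$, with eigenvalues $\lambda$ and $\mu$, such that
\[
\bigcup_{v\in\langle J\rangle}h_v(\Sigma\setminus\{0\})=\{\xi a+\zeta u:\xi,\zeta>0\}.
\]
The functional $\beta$ with $\beta(u)=1$ and $\ker\beta=\Rb a\oplus F$ is non-negative on $K$.
\end{lemma}
\begin{proof}
The pairs $(\alpha_{w,s}|_A,g_wb_s)_{s\in J}$ and the function $(v,s)\mapsto t(wv,s)$ form a tiling system in the plane $A$. By Proposition \ref{prop:tiling}(2), the sectors $h_v\Sigma$ have disjoint interiors. Sectors indexed by adjacent elements of the infinite dihedral group $\langle J\rangle$ share a boundary ray. So, in the circle of rays of $A$, they form a bi-infinite chain of consecutive arcs.

By \eqref{eqn:hom}, $m$ shifts this chain by two places. The union of the chain is therefore connected, invariant under $m$, and free of fixed rays. It must be one of the four open arcs between the eigenrays of $m$. This proves the first assertion.

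Given $w'\in W$, let $wv$ be the element of $w\langle J\rangle$ closest to $w'$. By Proposition \ref{prop:tiling}(1),
\[
C_{w'}\subset\{\alpha_{wv,s}\ge0,\ \alpha_{wv,s'}\ge0\}=h_v\Sigma+F.
\]
Hence $\beta\ge0$ on every tile, and so on $K$.
\end{proof}

\begin{definition}
The \emph{mirror} of $m$ is the reflection $r_m:=\Id-2\beta\otimes u$. We let $\G$ be the subgroup of $\GL(V)$ generated by $\G_0$ and all the mirrors.
\end{definition}

Note that $r_m$ commutes with $m$, preserves $A$, and is the identity on $F$.

\section{Mirrors and Convexity}\label{sec:mirrors}

We want to apply Proposition \ref{prop:tiling} again, this time to the mirrors. There are infinitely many of them, so we cannot compute all their relative positions. We use the dynamics of the meridians instead. Roughly, two mirrors at a positive angle must meet in a codimension two face of $K$. Both meridians preserve this face, and that forces the angle to be right.

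\begin{lemma}\label{lem:mirrors}
Let $m,m'$ be meridians with mirrors $\Id-2\beta\otimes u$ and $\Id-2\beta'\otimes u'$, where $\beta,\beta'\ge0$ on $K$. If the mirrors are distinct, then one of the following holds:
\begin{enumerate}
\item $\beta(u')=\beta'(u)=0$,
\item $\beta(u')<0$, $\beta'(u)<0$ and $\beta(u')\beta'(u)\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $x=x_a+\beta(x)u+x_F$ according to the eigenspaces $\Rb a\oplus\Rb u\oplus F$ of $m$. Since $K$ is closed and $m$-invariant, every $x\in K$ satisfies
\begin{equation}\label{eqn:components}
x_a=\lim_{n\to\infty}\lambda^{-n}m^nx\in K,\qquad
x_F=\lim_{n\to\infty}m^{-n}x\in K.
\end{equation}
So the projection $\pi:=\Id-\beta\otimes u$ maps $K$ into $K$. In particular, $K\cap\ker\beta=\pi(K)$ spans $\ker\beta$. The same holds for $\pi':=\Id-\beta'\otimes u'$.

\medskip
\noindent\textbf{Step 1: $\ker\beta\ne\ker\beta'$.}
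Suppose not. After rescaling, $\beta'=\beta$, and then $u'=u+y_a+y_F$ with $y_a\in\Rb a$ and $y_F\in F$. Choose $x\in K$ with $\beta(x)=1$. For every $n\in\Zb$, the cone $K$ contains
\[
m^n\pi'm^{-n}x=x-u-(\lambda/\mu)^ny_a-\mu^{-n}y_F.
\]
Rescaling and letting $n\to\pm\infty$, we get $-y_a\in K$ and $-y_F\in K$. Thus $u-u'\in K$. By symmetry $u'-u\in K$, so $u=u'$. Then the two mirrors coincide, a contradiction.

\medskip
\noindent\textbf{Step 2: $\beta'(u)\le0$ and $\beta(u')\le0$.}
By Step 1, there is $x\in K\cap\ker\beta'$ with $\beta(x)>0$. Then
\[
0\le\beta'(\pi x)=-\beta(x)\beta'(u).
\]
The other inequality is symmetric.

\medskip
\noindent\textbf{Step 3: if $\kappa:=\beta(u')\beta'(u)<1$, then (1) holds.}
Let $L:=\ker\beta\cap\ker\beta'$. As $\kappa\ne1$, we have $V=L\oplus\Sp\{u,u'\}$. The map $\pi\pi'$ is the identity on $L$, and
\[
\pi\pi'u'=0,\qquad \pi\pi'u=\kappa u-\beta'(u)u'.
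\]
Since $0\le\kappa<1$, the powers of $\pi\pi'$ converge to a projection onto $L$. This projection maps $K$ into $K$, so $K\cap L$ spans $L$.

Let $x\in K\cap L$. Then $x=x_a+x_F$, and both terms lie in $K$ by \eqref{eqn:components}. As $\beta'\ge0$ on $K$ and $\beta'(x)=0$, both terms lie in $L$. So $mx=\lambda x_a+x_F\in L$. It follows that $mL=L$.

The image of $K$ in the plane $V/L$ is the whole quadrant $\{\beta\ge0,\ \beta'\ge0\}$, because $K\cap\ker\beta$ and $K\cap\ker\beta'$ map onto its two boundary rays. The map $m$ preserves this quadrant and the first of these rays, so it also preserves the second. Hence $\beta'$ is an eigenfunctional of $m$. It is not proportional to $\beta$, and $\mu$ is a simple eigenvalue, so its eigenvalue differs from $\mu$. Therefore $\beta'(u)=0$. By symmetry, $\beta(u')=0$.
\end{proof}

Let $\wh S$ be the set of distinct mirrors, and choose a pair $(\beta,u)$ as above for each of them. The cone $\wh C$ cut out by the inequalities $\beta\ge0$ contains $K$. By Lemma \ref{lem:mirrors}, these pairs and the constant function $t\equiv1$ form a tiling system; condition (C) is vacuous. Let $\wh W\le\G$ be the group generated by the mirrors, and set
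\[
\wh K:=\overline{\wh W\cdot\wh C},\qquad \Om:=\Pb(\inte\wh K).
\]

\begin{proposition}\label{prop:discrete}
The cone $\wh K$ is proper and $\G$-invariant. The group $\G$ maps isomorphically onto a discrete subgroup of $\Aut(\Om)$.
\end{proposition}
\begin{proof}
The group $\G_0$ permutes the mirrors by conjugation and preserves $K$. So it preserves $\wh C$ and normalizes $\wh W$. Hence $\G=\wh W\G_0$ preserves $\wh W\cdot\wh C$.

By strong irreducibility, every line in $V$ has an infinite $\G_0$-orbit. Applied to $\Rb u$, this shows that $\wh S$ is infinite. So $\wh K$ is proper, by Proposition \ref{prop:tiling} and Observation \ref{obs:proper}.

Suppose $\wh w\in\wh W$ and $v\in W^+$ are such that $\wh wg_v$ sends $[e_0]$ into the open set $\Pb(\inte C)$. As $\wh K$ is proper and invariant, $\wh wg_ve_0\in\inte C$. Both this vector and $g_ve_0$ lie in $\inte\wh C$. Proposition \ref{prop:tiling}(2) for the mirrors gives $\wh w=\Id$. The same statement for the tiles $C_w$ then gives $v=1$. This proves that $\G\to\PGL(V)$ is injective with discrete image.
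\end{proof}

From now on we identify $\G$ with its image in $\Aut(\Om)$.

\section{Co-compactness}\label{sec:cocompact}

The tiles $\Pb(C_w)$ are not compact subsets of $\Om$, since their acute ridges lie in $\bdry$. However, a high power of the meridian carries any point near such a ridge close to a fixed compact piece of the mirror. The next lemma makes this precise, for two crossing ridges at once.

Let $Z\subset\wh K$ be the closure of the union of the cones $\g C_w$, for $\g\in\G$ and $w\in W$.

\begin{lemma}\label{lem:local}
Let $w\in W$ and $p\in C_w\setminus\{0\}$. There are a neighborhood $N$ of $p$ and a compact set $D\subset\inte Z$ such that $N\cap\inte C_w\subset\G\cdot D$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:faces}, $J:=\{s:\alpha_{w,s}(p)=0\}$ is admissible. We use the notation of Section \ref{subsec:product}; note that $p\in A_0$. Choose an open neighborhood $B_0$ of $p$ in $A_0$, and open balls $B_k$ about $0$ in $A_k$, such that
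\[
B_0+(B_1\cap\Sigma_1)+(B_2\cap\Sigma_2)\subset C_w.
\]
For $k=1,2$, let $Y_k:=\bigcup_{v\in\langle J_k\rangle}h_v(B_k\cap\Sigma_k)$. If $J_k$ is an acute pair, let $m_k:=m(w,J_k)$ and let $r_k$ be its mirror. Otherwise set $m_k=r_k=\Id$. Put $Z_k:=\overline{Y_k\cup r_kY_k}\subset A_k$. By \eqref{eqn:product}, $B_0+Y_1+Y_2$ lies in a union of tiles. Applying $r_1$ and $r_2$ and taking closures gives
\begin{equation}\label{eqn:box}
B_0+Z_1+Z_2\subset Z.
\end{equation}

\noindent\textbf{Claim.} \emph{There is a compact set $D_k$ in the interior of $Z_k$, relative to $A_k$, such that every sufficiently small interior point of $\Sigma_k$ is carried into $D_k$ by a power of $m_k$.}

\medskip
\noindent\emph{Proof of Claim.}
If $J_k$ is empty, then $A_k=0$ and there is nothing to prove. If $J_k=\{s\}$, then $\Sigma_k$ and $h_s\Sigma_k$ are the two rays of the line $A_k$. So $Z_k$ is a neighborhood of $0$, and a small closed interval about $0$ serves as $D_k$.

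Suppose $J_k=\{s,s'\}$. In the coordinates $(\xi,\zeta)$ of Lemma \ref{lem:quadrant},
\[
m_k(\xi,\zeta)=(\lambda\xi,\mu\zeta),\qquad r_k(\xi,\zeta)=(\xi,-\zeta).
\]
Let $E:=\Sigma_k\cup h_s\Sigma_k$. On $E\setminus\{0\}$, the slope $\zeta/\xi$ lies between two positive constants. The sets $m_k^nE$, $n\in\Zb$, cover the open quadrant. Moreover, there is a ball $B$ about $0$ such that $m_k^n(E\cap B)\subset Y_k$ for all $n$.

Let $y=(\xi,\zeta)$ with $1/2<\xi<2\lambda$ and $0<\zeta<\delta$, and choose $n$ with $y\in m_k^nE$. The slope of $y$ is comparable to $(\mu/\lambda)^n$, so $n\to+\infty$ uniformly as $\delta\to0$. Since $m_k^{-1}$ is a contraction, we can fix $\delta$ so that $m_k^{-n}y\in B$ for all such $y$. Then $y\in Y_k$. Therefore
\[
(1/2,2\lambda)\times(-\delta,\delta)\subset Z_k.
\]
Take $D_k:=[1,\lambda]\times[0,\delta/2]$. Given $x\in\Sigma_k\setminus\{0\}$, choose $n$ so that the first coordinate of $m_k^nx$ lies in $[1,\lambda]$. As $x\to0$, we have $n\to+\infty$, so the slope of $m_k^nx$ tends to $0$. Hence $m_k^nx\in D_k$ for small $x$. This proves the claim.

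\medskip
Let $D_0\subset B_0$ be a compact neighborhood of $p$ in $A_0$, and set $D:=D_0+D_1+D_2$. By \eqref{eqn:box}, $D\subset\inte Z$. If $x\in\inte C_w$ is close to $p$, then its $A_0$-component lies in $D_0$, and its $A_k$-component is a small interior point of $\Sigma_k$. Each $m_k$ changes only the $A_k$-component. So the claim gives $m_1^{n_1}m_2^{n_2}x\in D$ for some $n_1,n_2$.
\end{proof}

\begin{proposition}\label{prop:cocompact}
The group $\G$ acts co-compactly on $\Om$.
\end{proposition}
\begin{proof}
The set $U:=\Pb(\inte Z)$ is a non-empty $\G$-invariant open subset of $\Om$. Each $\Pb(C_w)$ is compact, and the tiles fall into four $\G_0$-orbits. So Lemma \ref{lem:local} provides a compact set $Q\subset U$ such that $\G\cdot Q$ contains $\g\Pb(\inte C_w)$ for all $\g$ and $w$.

The union of these open tiles is dense in $\Pb(Z)$. Since the action is proper, $\G\cdot Q$ is closed in $\Om$. Thus $U\subset\G\cdot Q\subset U$. Hence $U$ is both open and closed in $\Om$, and $\Om=\G\cdot Q$.
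\end{proof}

\part{Rank one without relative hyperbolicity}\label{part:hyperbolicity}

\section{A Rank One Isometry}\label{sec:rank-one}

We apply the half triangle test to a line through the center of $P$. The symmetry of the construction supplies the one global fact about $\Om$ that the test needs.

\begin{proposition}\label{prop:rank-one}
The element $\g=\g_1$ of Lemma \ref{lem:irreducible} is a rank one isometry of $\Om$.
\end{proposition}

\begin{proof}
The eigenvalues of $\g$ are $\nu_1,1,1,1,\nu_1^{-1}$, so $\g$ is biproximal. The invariant line $\Pb(\Sp\{e_0,e_1\})$ contains $[e_0]\in\Om$. Hence $\g$ has a unique axis, with endpoints $\g^\pm=[v_1^\pm]$.

Let $\theta:=\operatorname{diag}(1,-1,-1,-1,-1)$. It permutes the pairs $(\alpha_s,b_s)$ by $(i,\eta)\mapsto(i,-\eta)$ and $\e\mapsto-\e$. This permutation preserves the types and the angles $\psi_s$. So $\theta$ permutes the tiles, and by conjugation it permutes the meridians and the mirrors. Thus $\theta\wh K=\wh K$. If $z\in\wh K$ has $z_0=0$, then $-z=\theta z\in\wh K$, so $z=0$.

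Now suppose that the axis is contained in a half triangle, with third vertex $[z]\in\bdry$. Write $z=z_+v_1^++z_-v_1^-+z'$ with $z'\in\Sp\{e_2,e_3,e_4\}$. By the previous paragraph, $z_++z_-=z_0\ne0$.

If $z_+\ne0$, then $\g^n[z]\to\g^+$. The boundary segments joining $\g^-$ to $\g^n[z]$ then converge to $[\g^-,\g^+]$. This is impossible, because $\bdry$ is closed and the axis lies in $\Om$. If $z_-\ne0$, the same argument applies to $\g^{-1}$.
\end{proof}

\section{Chains of Half Triangles: Proof of Theorem \ref{thm:main}}\label{sec:chains}

\subsection{Crossing meridians}
We say that two meridians \emph{cross} if they have the form $m(w,J_1)$ and $m(w,J_2)$, where $J_1\subset S_1$ and $J_2\subset S_2$ are acute pairs and $J_1\cup J_2$ is admissible. The last condition means that the edge $J_2$ of the cube lies in the square $J_1$.

\begin{lemma}\label{lem:triangle}
If $m_1$ and $m_2$ cross, then $\langle m_1,m_2\rangle\cong\Zb^2$. Moreover, there is an open triangle in $\Om$, with sides in $\bdry$, whose vertices are fixed by $m_1$ and $m_2$ and include both apexes.
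\end{lemma}
\begin{proof}
In the splitting \eqref{eqn:splitting}, $A_0$ is a line. The meridian $m_k$ expands $A_k$ and is the identity on the other two summands. This gives the first assertion.

Let $[a_k]$ be the apex of $m_k$, with eigenvalue $\lambda_k$, and let $L:=A_0\oplus\Rb a_1\oplus\Rb a_2$. Averaging an interior point of $\wh K$ over the finite group $\langle r_{m_1},r_{m_2}\rangle$ shows that $L$ meets $\inte\wh K$. The three components of a point $x\in\wh K\cap L$ are the limits of
\[
(m_1m_2)^{-n}x,\qquad \lambda_1^{-n}m_1^nx,\qquad \lambda_2^{-n}m_2^nx,
\]
so they lie in $\wh K$. As $\wh K$ is proper, $\wh K\cap L$ is the sum of three rays, one in each of these lines. Thus $\Pb(L)\cap\Om$ is the required triangle.
\end{proof}

In particular, every meridian has axes that lie in half triangles. The next lemma says that these half triangles are all linked to one another.

\begin{lemma}\label{lem:connected}
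Any two meridians are joined by a finite chain of meridians in which consecutive terms cross. The meridians generate $\G_0$.
\end{lemma}
\begin{proof}
The incidence graph of the edges and the squares of the $4$-cube is connected. So, for fixed $w$, all the meridians $m(w,J)$ are joined by chains. Every $s\in S$ belongs to an acute pair $J$, and $m(ws,J)=m(w,J)$. Since $S$ generates $W$, the first assertion follows.

Let $N\le W^+$ be the normal closure in $W$ of the products $ss'$ over all acute pairs. In $W/N$, all generators of the same type become equal. Some generator of type 1 commutes with some generator of type 2, so $W/N$ has order at most four. Hence $N=W^+$. So $W^+$ is generated by the elements $wss'w^{-1}$, and their images in $\G_0$ are meridians or inverses of meridians.
\end{proof}

The following argument is a version of the criteria in \cite{AAS,BDM}.

\begin{proposition}\label{prop:not-rh}
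No finite index subgroup of $\G$ is relatively hyperbolic.
\end{proposition}
\begin{proof}
Suppose that $\G'\le\G$ has finite index and is relatively hyperbolic. Choose $n\ge1$ such that $\g^n\in\G'$ for all $\g\in\G$.

Let $\g\in\G$ and let $m$ be a meridian. By Lemma \ref{lem:triangle}, $\g m^n\g^{-1}$ lies in a subgroup of $\G'$ isomorphic to $\Zb^2$. By Fact \ref{fact:parabolic}, it lies in a unique maximal parabolic subgroup $H(\g,m)$, and this subgroup contains its centralizer in $\G'$. Thus $H(\g,m)=H(\g,m')$ whenever $m$ and $m'$ cross. By Lemma \ref{lem:connected}, $H(\g):=H(\g,m)$ does not depend on $m$.

If $\delta$ is a meridian or a mirror, then $\delta$ commutes with a meridian, so $H(\g\delta)=H(\g)$. These elements generate $\G$. Hence $H:=H(\g)$ does not depend on $\g$ either. For $\g\in\G'$, we get $\g H\g^{-1}=H(\g)=H$. Since $H$ is its own normalizer, $H=\G'$. This contradicts the requirement that peripheral subgroups be proper.
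\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Propositions \ref{prop:discrete} and \ref{prop:cocompact}, $(\Om,\G)$ is a divisible Hilbert geometry. The group $\G$ is strongly irreducible by Lemma \ref{lem:irreducible}. It contains a rank one isometry by Proposition \ref{prop:rank-one}, and a copy of $\Zb^2$ by Lemma \ref{lem:triangle}. So it is acylindrically hyperbolic by Theorem \ref{thm:islam}(3). Part (2) is Proposition \ref{prop:not-rh}.

Finally, $\G$ is finitely generated because it acts properly and co-compactly. By Selberg's lemma it has a torsion-free subgroup $\G'$ of finite index. This subgroup contains a positive power of $\g_1$, which is biproximal with the same axis and hence has rank one. Then $\Om/\G'$ is the required manifold. \qed

\part{Applications}\label{part:applications}

\section{Proofs of Proposition \ref{prop:simplicial} and Proposition \ref{prop:divergence}}\label{sec:applications}

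Both proofs compare the chains of Lemma \ref{lem:connected} with the rank one isometry $\g=\g_1\in\G_0$.

\medskip
\noindent\textbf{Proposition \ref{prop:simplicial}.} \emph{The simplicial distance on $\bdry$ takes every value in $\{0,1,2,\dots\}\cup\{\infty\}$.}

\begin{proof}
By Theorem \ref{thm:islam}(1), $\spl(\g^-,\g^+)=\infty$. Let $x$ be the apex of a meridian. It lies on a non-trivial boundary segment, so $x\ne\g^\pm$ and $\g^{\pm n}x\to\g^\pm$. The points $\g^{\pm n}x$ are again apexes of meridians. So $\spl(\g^{-n}x,\g^nx)$ is finite, by Lemmas \ref{lem:triangle} and \ref{lem:connected}.

For each $k$, the set of pairs with $\spl\le k$ is closed, since $\bdry$ is compact and limits of boundary segments lie in $\bdry$. Hence $\spl(\g^{-n}x,\g^nx)\to\infty$. Thus $\spl$ takes arbitrarily large finite values. Every smaller value occurs along a shortest polygonal path.
\end{proof}

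Next recall the definition of divergence \cite[Section 3]{DMS}. Fix a small $\delta>0$ and a large $k>0$. For points $x,y,z$ of a geodesic space, take the infimal length of a path from $x$ to $y$ that avoids the ball of radius $\delta\, d(z,\{x,y\})-k$ about $z$. The \emph{divergence} at $R$ is the supremum of this quantity over all triples with $d(x,y)\le R$. Its growth type is a quasi-isometry invariant of one-ended finitely generated groups, and for $\G$ it can be computed in $(\Om,\hil)$.

A finitely generated group is \emph{wide} if none of its asymptotic cones has a cut point. We quote three results.

\begin{fact}\label{fact:thick}\
\begin{enumerate}
\item \cite[Theorem 1.10]{IZ21} Let $(\Om,\G)$ be divisible and $A\le\G$ abelian. Let $\operatorname{Min}(A)$ be the set of points of $\Om$ at which every element of $A$ attains its translation length. Then the centralizer of $A$ in $\G$ acts co-compactly on the closed convex hull of $\operatorname{Min}(A)$ in $\Om$.
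\item \cite[Theorem 6.5]{DS} A finitely generated group with a central element of infinite order is wide or virtually cyclic.
\item \cite[Section 4, in particular Corollary 4.17]{BD} Suppose a group is generated by finitely generated, undistorted, wide subgroups $H_1,\dots,H_n$, and each $H_i\cap H_{i+1}$ is infinite and finitely generated. Then its divergence is at most quadratic.
\end{enumerate}
\end{fact}

\noindent\textbf{Proposition \ref{prop:divergence}.} \emph{The group $\G$ has quadratic divergence.}

\begin{proof}
\emph{Upper bound.} Let $A$ be generated by one meridian or by two crossing meridians. Then $A$ fixes the vertices of a triangle as in Lemma \ref{lem:triangle}. The part of $\Om$ spanned by three boundary fixed points of an automorphism lies in its minimal translation set \cite[Section 3.9]{Isl}. So $\operatorname{Min}(A)$ is non-empty. By Fact \ref{fact:thick}(1) and the \v{S}varc--Milnor lemma, the centralizer of $A$ is finitely generated and undistorted. It contains $\Zb^2$, so it is wide by Fact \ref{fact:thick}(2).

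Since $\G$ is finitely generated, it is generated by finitely many meridians and their mirrors. By Lemma \ref{lem:connected}, these meridians all occur in one chain $m_1,\dots,m_n$ in which consecutive terms cross. Let $H_i$ be the centralizer of $m_i$. It contains $m_i$ and $r_{m_i}$, and $H_i\cap H_{i+1}$ is the centralizer of $\langle m_i,m_{i+1}\rangle$. So Fact \ref{fact:thick}(3) applies.

\emph{Lower bound.} This is the standard consequence of contraction. Identify the axis $\ell$ of $\g$ isometrically with $\Rb$, and take $\pi_\ell$ and $c_\ell$ from Theorem \ref{thm:islam}(2). That statement implies
\begin{equation}\label{eqn:lipschitz}
|\pi_\ell x-\pi_\ell y|\le\hil(x,y)+2c_\ell\qquad(x,y\in\Om).
\end{equation}
Fix $0<\vartheta<1/4$ and let $R$ be large. Consider a rectifiable path from $-R$ to $R$ that avoids the ball of radius $4\vartheta R$ about $0\in\ell$. Mark points along it at arclength spacing $\vartheta R$, including both ends; the last step may be shorter.

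Let $x,y$ be consecutive marked points with $|\pi_\ell x|\le2\vartheta R$. Then $\hil(x,\pi_\ell x)\ge2\vartheta R$, so $[x,y]$ stays at distance at least $\vartheta R>c_\ell$ from $\pi_\ell x$. Hence $|\pi_\ell x-\pi_\ell y|<c_\ell$.

Consider the last marked point whose projection is less than $-2\vartheta R$. By \eqref{eqn:lipschitz}, the next one projects into $[-2\vartheta R,0]$. At least $2\vartheta R/c_\ell$ further steps are needed before the projection exceeds $2\vartheta R$. So the path has length at least $(2\vartheta R/c_\ell-1)\vartheta R$. As $\vartheta$ can be arbitrarily small, the divergence is at least quadratic.
\end{proof}

\end{document}
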